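\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\sh}{\mathfrak s}
\newcommand{\bu}{\mathbf u}
\newcommand{\ba}{\mathbf a}
\newcommand{\tb}{\tilde\beta}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
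\title{Instantaneous loss of all H\"older regularity for SQG\\ in the critical Sobolev space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for generic data in the critical space $H^2(\bbT^2)$, the inviscid surface quasi-geostrophic (SQG) equation has no solution in $L^\infty_tC^\alpha$ for any $\alpha>0$, and none in $L^\infty_tH^s$ for any $s>\frac12$. More precisely, every $L^3_{t,x}$ weak solution leaves every space $W^{s,p}$ with $sp>1$, at once and in every ball. The same norms inflate along smooth solutions whose data are small in $H^2\cap C^1$. The proof iterates a weak instability of thin fronts.
\end{abstract}

\section{Introduction}

\subsection{Main results}

We study the initial value problem on $\bbT^2=(\bbR/\bbZ)^2$ for
\begin{equation}\label{SQG}\tag{SQG}
\rd_t\theta+u[\theta]\cdot\nb\theta=0,\qquad u[\theta]=\nb^\perp(-\Delta)^{-\frac12}\theta,\qquad \nb^\perp=(-\rd_2,\rd_1).
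\end{equation}
Jeong and Kim \cite{JK} proved that the $H^2$ norm inflates for smooth data which are small in $H^2\cap W^{1,\infty}$, and that some data in this space have no solution in $L^\infty_tH^2$. This leaves open how much regularity is lost. Our first result is inflation in every space $W^{s,p}$ with $sp>1$. Throughout, $0<s<1$, $1<p<\infty$, and $W^{s,p}$ carries the Gagliardo norm.

\begin{maintheorem}[Strong norm inflation]\label{thm:main}
Let $sp>1$, and let $\bar\theta_0\in C^\infty(\bbT^2)$ be constant on a ball $\mathcal U$. For any $\epsilon,\delta,A>0$ there is $\theta_0\in C^\infty(\bbT^2)$, equal to $\bar\theta_0$ outside $\mathcal U$, with $\nrm{\theta_0-\bar\theta_0}_{H^2\cap C^1}<\epsilon$, whose smooth solution exists on an interval $[0,\delta^*]\subset[0,\delta]$ and satisfies
\[
\int_0^{\delta^*}\nrm{\theta(t)}_{W^{s,p}(\mathcal U)}\,dt>A .
\]
\end{maintheorem}

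\noindent Taking $\bar\theta_0=0$ gives inflation from $H^2\cap C^1$ to $H^s$ for every $s>\frac12$, and to $C^\alpha$ for every $\alpha>0$. The second result concerns weak solutions, understood in the sense of distributions.

\begin{maintheorem}[Nonexistence]\label{thm:nonexist}
There is a residual set of data $\theta_0\in H^2(\bbT^2)$ with the following property. For every $\delta>0$, every weak solution $\theta\in L^3((0,\delta)\times\bbT^2)$ with datum $\theta_0$, every ball $\mathcal U$ and all $sp>1$,
\[
\int_0^\delta\nrm{\theta(t)}_{W^{s,p}(\mathcal U)}\,dt=\infty .
\]
In particular, there is no solution in $L^\infty([0,\delta];H^s)$ with $s>\frac12$, and none in $L^\infty([0,\delta];C^\alpha)$ with $\alpha>0$. With $\mathcal U=\bbT^2$, the same holds for a residual subset of $H^2\cap C^1$.
\end{maintheorem}

\begin{remark}
\begin{itemize}
\item Residual sets are dense, so the data can be arbitrarily small. They are bounded, so global bounded weak solutions exist \cite{Res,Mar}. No symmetry, uniqueness or conservation law is assumed of the solution.
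\item The H\"older range is complete. The Sobolev range stops at the regularity of a jump discontinuity. We have \emph{not} been able to decide whether $H^2$ data can also lose $H^s$ regularity for $0<s\le\frac12$.
\end{itemize}
\end{remark}

\subsection{Well-posedness and ill-posedness theory for SQG}

The equation is locally well-posed in $H^s$ for $s>2$; see \cite{CMT}. The closest earlier results on ill-posedness fall into two groups.
\begin{itemize}
\item \textbf{Critical data.} Mild ill-posedness in $W^{1,\infty}$ is due to Elgindi and Masmoudi \cite{EM}. Strong ill-posedness in $H^2$ was proved in \cite{JK} and, independently, by C\'ordoba and Mart\'inez-Zoroa \cite{CM}. Cozzi, Harrison and Radke \cite{CHR} recently treated $W^{3,1}$. In these works the norm that blows up is the critical one.
\item \textbf{Supercritical data.} For $\frac32<s<2$, nonexistence in $H^s$ was shown in \cite{CM}, and C\'ordoba, Mart\'inez-Zoroa and O\.za\'nski \cite{CMO} constructed solutions whose Sobolev exponent decreases continuously in time. For $1<s<2$, Chen, Miao and Xie \cite{CMX} obtained $H^s$ data whose solution instantly leaves $H^\sigma$ for all $\sigma>s(3-s)/(1+2s-s^2)$. This threshold exceeds $1$, and the gap closes as $s\to2$.
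\end{itemize}
Theorem \ref{thm:nonexist} gives a gap of $\frac32$ derivatives at $s=2$ itself.

\section{Ingredients of the proof}

This section is informal and is not used in the proofs.

\subsection{Strategy in the critical case}

Following Bourgain and Li \cite{BL}, one first creates a large Lagrangian deformation and then lets it act on a small perturbation; see also \cite{EJ,JK,CM}. Data bounded in $H^2$ and spread over $N$ dyadic scales have a velocity gradient of size at most $\sqrt N$. This is enough to inflate the $H^2$ norm. To lose a positive number of derivatives one needs a deformation of size $e^{cN}$, and to lose all H\"older regularity one needs much more.

\subsection{Difficulties below the critical regularity}

\noindent\textit{Thin fronts.} A deformation of size $D$ turns a small bump into a thin sheet with a large gradient. If an instability of the sheet produces a much larger deformation, the process can be repeated. A cascade of filament instabilities was observed numerically by Scott and Dritschel \cite{SD}. Nested layers which carry tiny seeds for later instabilities also appear in recent blow-up constructions for other equations \cite{ABC,Zh,Dai}.

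\medskip\noindent\textit{A weak resonance.} The instability must be slow compared with the stretching that it causes. We use two strong increasing fronts, which alone are stable, and a very weak decreasing front between them. They are unstable in a narrow band of wavelengths, by the classical resonance of counter-propagating waves \cite{Br}. The outer deformation sweeps each wavelength through the band, and as in a Landau--Zener crossing the total growth is only a power of $D$.

\medskip\noindent\textit{The cat's eye.} The weak front lies at a critical point of the shear, so it responds linearly even when the wave is fairly large. At the same time, the wave creates a Kelvin cat's eye in a region where $\theta$ is constant. The hyperbolic point of the eye stretches by $\exp(c\log^3D)$. After enough repetitions, all other costs are negligible powers of the deformation. To justify the instability we use high order approximations in the manner of Grenier \cite{Gr}, and control high norms by low ones as in Guo and Strauss \cite{GS}.

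\medskip\noindent\textit{The last filament.} We finally put a bump at the hyperbolic point. It becomes a filament whose amplitude is a tiny power of its thickness. Its gradient is far too large for Gronwall's inequality, so we control it in a Gevrey class in coordinates adapted to the filament.

\subsection{Organization of the paper}

Section \ref{sec:key} contains the Key Lemma, which is one step of the cascade. We start and iterate the cascade in Section \ref{sec:def}. In Section \ref{sec:non} we deduce Theorem \ref{thm:nonexist} from Theorem \ref{thm:main}, which is proved in Section \ref{sec:inf}.

\section{The Key Lemma}\label{sec:key}

A \emph{drift} is a divergence-free field $v$, smooth in $x$ and continuous in $t$. Given a $C^1$ path $M(t)\in SL_2(\bbR)$ with $M(0)=I$, we consider
\begin{align}
\rd_t\theta+(u[\theta]+v)\cdot\nb\theta&=0\quad\text{on }\bbT^2,\label{torus}\\
\rd_t\vartheta+(\dot MM^{-1}x+u[\vartheta]+v)\cdot\nb\vartheta&=0\quad\text{on }\bbR^2.\label{plane}
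\end{align}
Below, $m\ge5$, $c\in(0,\frac1{100})$ and $C_0\ge10$ are absolute constants. The value of $C_0$ comes from Lemma \ref{lem:start} and does not depend on $m$ or $c$.

\begin{definition}
Let $\Omega_t$ be a disc or a parallelogram, moved by a continuous family of affine maps. Let $|v|$ be the supremum in time of the $C^m$ norm of $v$ outside $\Omega_t$. A smooth datum is \emph{$K$-stable on $[0,T]$ with hole $\Omega$} if the following holds on each initial subinterval. Whenever $|v|,|v'|\le1/K$, the corresponding smooth solutions $\theta,\theta'$ of \eqref{torus} are constant on $\Omega_t$, and
\[
\nrm{\theta(t)}_{H^3}\le K,\qquad \nrm{\theta(t)-\theta'(t)}_{L^2}\le K|v-v'| .
\]
Stability \emph{relative to $M$} is defined in the same way with \eqref{plane}. In this case $|v|$ is measured on $B(0,2K)\setminus\Omega_t$, and we also require $|M|\le K$ and $\Omega_t\cup\supp\vartheta(t)\subset B(0,K)$.
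\end{definition}

\noindent By the $H^3$ bound, the solution of a stable datum with $v=0$ stays smooth on $[0,T]$.

\begin{definition}
Let $T\le1$ and $B=D^{c/10}$. The path $M$ is \emph{$D$-admissible} on $[0,T]$ if there are a unit vector $e$ and $\kappa\in[1,B]$ such that $\lambda=|Me|$ satisfies
\[
|\dot MM^{-1}|\le B,\quad \lambda\ge B^{-1},\quad\lambda(T)\ge D,\qquad
C_0^{-1}\kappa\le\dot\lambda/\lambda\le C_0\kappa\ \text{ whenever }\lambda\ge D^{1/2}.
\]
\end{definition}

\begin{lemma}[Key Lemma]\label{lem:key}
There are $m,c,C$ such that the following holds for large $D$. Let $M$ be $D$-admissible on $[0,T]$. Then there are $T'\le T$ and $\vartheta_0\in C_c^\infty(\bbR^2)$, with $\nrm{\vartheta_0}_{H^3}\le D^{-1/2}$, which is $D^C$-stable relative to $M$ on $[0,T']$ with a hole $\Omega$. There is also a Lipschitz function $\lambda_*$ with
\[
\lambda_*(0)=1,\qquad 0\le\dot\lambda_*/\lambda_*\le D^C,\qquad \Lambda:=\lambda_*(T'),\quad\log\Lambda\asymp\log^3D,
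\]
which has the following property. Let $\Omega_t^\circ$ consist of the points of $\Omega_t$ at distance at least $D^{-C}$ from its boundary. Let $\vartheta$ be the solution with a drift $|v|\le D^{-C}$. Let $\bar u$ be divergence-free and $D^{-C}$-close to $\dot MM^{-1}x+u[\vartheta]$ in $C^2(\Omega_t^\circ)$, and let $\Phi$ be its flow. Fix $\sigma>0$. There are a point $\ba$ and a unit vector $e$ such that, as $D\to\infty$:
\begin{enumerate}
\item[(i)] The path $\nb\Phi(t,\ba)$ is $\Lambda^{9/10}$-admissible on $[0,T']$.
\item[(ii)] For $|l|\le\Lambda^{-\sigma}$, the trajectory of $\ba+le$ stays at distance at least $D^{-C}$ from the complement of $\Omega^\circ_t$. Put $\lambda_l=\min(\lambda_*,1/|l|)$. The linearized flow along this trajectory from $t'$ to $t\ge t'$ has norm at most $\Lambda^{o(1)}\lambda_l(t)/\lambda_l(t')$, and
\[
|\Phi(t,\ba+le)-\Phi(t,\ba+l'e)|\ge\Lambda^{-o(1)}\lambda_l(t)|l-l'|\qquad\text{for }|l'|\le|l| .
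\]
\item[(iii)] If $\bar u$ is changed by $\nu\le\Lambda^{-\sigma}$ in $C^2(\Omega^\circ_t)$, then (ii) remains true on any initial subinterval, after moving $\ba$ in the direction $e$ by at most $\Lambda^{o(1)}\nu$.
\end{enumerate}
\end{lemma}

\noindent The proof takes up the rest of this section. The constants $C_1,\dots,C_4,P,C_5,N$ below are chosen in this order. Then $m=P+2$, $c$ is taken small, and $D$ is taken large. In this section $\lesssim$ and $O(\cdot)$ allow a factor $C(\log D)^C$, while an explicit constant $C$ does not. The exponent in $R^{O(1)}$ is independent of $c$.

\step{1. Coordinates and profile.} Put
\[
R=D^c,\qquad L=D^2,\qquad\gamma^2R=C_1\log D,\qquad \ell=\gamma^{2/3},\qquad\iota=R^{-10}.
\]
Rotate so that $e=e_1$, and factor
\begin{equation}\label{QR}
M=\mathcal O\begin{pmatrix}\lambda&0\\0&1/\lambda\end{pmatrix}\begin{pmatrix}1&\mu\\0&1\end{pmatrix},\qquad \mathcal O\in SO_2 .
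\end{equation}
If $\mathbb A=\mathcal O^T\dot MM^{-1}\mathcal O$, then $\dot\lambda/\lambda=\mathbb A_{11}$ and $\lambda^2\dot\mu=\mathbb A_{12}+\mathbb A_{21}$. Write $x=\mathcal O(\lambda x_1/L,\,y/\lambda)$, $\vartheta=\kappa RD^{-1}\Theta$ and $d=\lambda/D$, and multiply time by $\kappa R$. Equation \eqref{plane} becomes
\begin{equation}\label{E}
\rd_t\Theta+\sh y\,\rd_1\Theta+(\bu[\Theta]+v)\cdot\nb\Theta=0,\qquad
\bu=d^{-1}\nb^\perp(-d^{-4}\rd_1^2-\rd_y^2)^{-\frac12},
\end{equation}
where $|\sh(t)|\le2R^{-9/10}d^{-2}$. At frequency $\xi$ in $x_1$, put $k=\xi/d^2$. Then $\bu=(-d^{-1}\rd_yG_k,\ idkG_k)$, where $G_k=(k^2-\rd_y^2)^{-1/2}$ has the Bessel kernel $\pi^{-1}K_0(|ky|)$.

Define $t_0<t_1<t_2$ by $d=R^{-C_3}$, $d=1-C_2\gamma$ and $d=1$. The time $T'$ corresponds to $t_2$. On $[t_0,t_2]$ we have $\dot d/d\asymp1/R$. Hence $t_2-t_0\lesssim R$ and $t_2-t_1\le C\gamma^{-1}\log D$.

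Let $\mathsf b$ be the multiple of $e^{-1/(1-y^2)}1_{|y|<1}$ with $\int\mathsf b^2=1$. For a small absolute $\varrho>0$, let $\beta_\pm\ge0$ be given by
\[
\beta_+^2=\frac\pi\varrho\Big(\mathsf b^2\Big(\frac{y-1}\varrho\Big)+\mathsf b^2\Big(\frac{y+1}\varrho\Big)\Big),\qquad
\beta_-^2=\frac{\gamma^2}\ell\,\mathsf b^2\Big(\frac y\ell\Big),\qquad I_\pm=\supp\beta_\pm .
\]
Let $F$ be the odd, compactly supported function with
\[
F'=\beta_+^2-\beta_-^2-(\pi-\gamma^2/2)\,\iota\big(\mathsf b^2(\iota y-2)+\mathsf b^2(\iota y+2)\big).
\]
We call the support of the last term the \emph{far zone}. The shear generated by $F$ is $U/d$, where $U=\pi^{-1}\log|\cdot|*F'$. Let $V$ be $\pi^{-1}\log|\cdot|*\beta_+^2$ minus its value at $0$. For small $\varrho$, $V$ has a zero $y_*\in(1.35,1.5)$ with $V'(y_*)>0$, and $V\le\log\varrho+C$ on $I_+$. Moreover,
\[
|U-U(0)-V|\lesssim\gamma^2\ \text{ for }|y|\le3,\qquad |U'|\le C\min(1,|y|+\ell),\qquad |U^{(i)}|\lesssim1+\gamma^2\ell^{-i}\quad(i\ge1).
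\]
Put $\beta=\beta_++\beta_-$, $\tb=(\beta^2+\iota)^{1/2}$ and $\nrm w_*=\nrm{w/\tb}_{L^2_y}$. Our choice of bump gives $|\tb'|\lesssim\tb/\ell$ and $|\rd^i\mathsf b^2|\le C_i\mathsf b$.

\step{2. The spectrum of the strong fronts.} Let $H_k=V+\beta_+G_k\beta_+$, a self-adjoint operator on $L^2(I_+)$.

\step{Claim I.} There are absolute constants $k_c>k_c'>0$ such that
\[
\operatorname{dist}(0,\operatorname{spec}H_k)\ge C^{-1}\varpi(k),\qquad \varpi(k):=\min\big(1,\,\big||k|-k_c\big|,\,\big||k|-k_c'\big|\big).
\]
Near $k_c$ the top eigenvalue $\Delta(k)$ is simple, with $\Delta(k_c)=0$ and $\Delta'(k_c)<0$. The unit eigenfunction at $k_c$ is $\mathsf e=-\beta_+\Psi/V$, where $\Psi=G_{k_c}(\beta_+\mathsf e)$ is smooth and positive.

\begin{proof}
Suppose that $\beta_+f$ has mean zero on each of the two fronts. Then
\[
\langle G_k\beta_+f,\beta_+f\rangle\le\nrm{\beta_+f}_{\dot H^{-1/2}}^2\le C\varrho\nrm{\beta_+f}^2_{L^2}\le C\nrm f^2_{L^2}.
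\]
By min--max, for small $\varrho$ the even and the odd sector each have at most one spectral point above $-1$, and it is a simple eigenvalue. For $k>0$ these eigenvalues have negative derivative, since $\rd_kG_k=-kG_k^3$. They disappear as $k\to\infty$. As $k\to0$, the even one tends to $+\infty$. The Rayleigh quotient of $\beta_+\operatorname{sgn}y$ tends to
\[
\frac1{4\pi^2}\iint\log|y-y'|\,(\operatorname{sgn}y-\operatorname{sgn}y')^2\beta_+^2(y)\beta_+^2(y')\,dy\,dy'+o_\varrho(1)=2\log2+o_\varrho(1).
\]
So each eigenvalue crosses zero exactly once, transversally. Since $G_k$ has a positive kernel, the top eigenvalue is simple with a positive eigenfunction, and it is the even one. Smoothness of $\Psi$ follows from the eigenvalue equation by bootstrapping.
\end{proof}

\step{3. One frequency.} For a parameter $\chi\in[0,1]$, the linearization of \eqref{E} at $\chi F$, at frequency $\xi$, is
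\[
\cL w=\rd_tw+i\xi\sh y\,w+i\chi dk\,(U+F'G_k)w .
\]

\step{Claim II.} On $[t_0,t_2]$ there are self-adjoint operators $\frac12\le Q(t,\xi)\le2$, independent of $\chi$, such that $\cL w=0$ implies, for $f=w/\tb$,
\[
\Big|\frac d{dt}\langle Qf,f\rangle\Big|\le\nu\,\langle Qf,f\rangle,\qquad
\nu(t,\xi):=C\Big(\frac{\gamma^3}{\varpi(k)^2+\gamma^2}+\frac{\gamma^{9/4}}{\varpi(k)+\gamma}\Big).
\]
The operators $Q$ and $\rd_tQ$ are Lipschitz in $\xi$ with constant $R^{O(1)}$.

\begin{proof}
We have $\nrm{kG_k}\le1$. Up to an operator of norm $C\sqrt\iota$, the equation for $f$ is therefore
\[
i\dot f=\xi\sh yf+\chi dk\big(U+(\beta_+-\beta_-)G_k\beta\big)f.
\]
Split $f=(f_+,f_-,f_0)$ according to $I_+$, $I_-$ and the rest. Then $f_0$ decouples, and
\[
i\dot f_+=\mathcal Af_++\chi dk\,\mathcal Cf_-,\qquad i\dot f_-=\mathcal Bf_--\chi dk\,\mathcal C^*f_+,\qquad \mathcal C=\beta_+G_k\beta_- .
\]
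Here $\mathcal A$ and $\mathcal B$ are self-adjoint, and $\nrm{\mathcal C}\le C\gamma K_0(|k|/2)$. After subtracting the scalar $\chi dkU(0)$ from both, $\mathcal A-\chi dkH_k$ and $\mathcal B$ are $O((1+|k|)\gamma^{4/3})$. The form $\nrm{f_+}^2+\nrm{f_0}^2-\nrm{f_-}^2$ is conserved.

Let $Y=H_k(H_k^2+C'^2\gamma^2)^{-1}\mathcal C$, multiplied by a smooth cutoff in $k/\iota$ which vanishes for $|k|\le\iota$ and equals $1$ for $|k|\ge2\iota$. By Claim I, $\nrm Y\le C\nrm{\mathcal C}/(\varpi+C'\gamma)\le\frac14$ for a large constant $C'$. The function $g=f_-+Y^*f_+$ satisfies
\[
i\dot g=(\mathcal B+\chi dkY^*\mathcal C)g+\big(Y^*\mathcal A-\mathcal BY^*-\chi dk\,\mathcal C^*-\chi dk\,Y^*\mathcal CY^*+i\dot Y^*\big)f_+ .
\]
The operator acting on $g$ is self-adjoint. The one acting on $f_+$ is bounded by $\nu$. Indeed, for $|k|\ge2\iota$,
\[
Y^*H_k-\mathcal C^*=-C'^2\gamma^2\mathcal C^*(H_k^2+C'^2\gamma^2)^{-1},
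\]
while $|k|\nrm{\mathcal C}\lesssim\iota$ for smaller $k$. Also $|\dot k/k|\le C/R\le C\gamma^2$ gives $\nrm{\dot Y}\le C\gamma^3/(\varpi^2+\gamma^2)+O(\gamma^3)$. Now take $\langle Qf,f\rangle=\nrm{f_+}^2+\nrm{f_0}^2-\nrm{f_-}^2+2\nrm g^2$.
\end{proof}

Each frequency crosses each resonance once, with $|\dot k|\asymp1/R$. Let $\nu^\sharp(t,\xi)=\sup_{j\in\bbZ}\nu(t,\xi+jk_c)$. Only boundedly many shifts $\xi+jk_c$ can have $\varpi<1$. Taking $C_2$ large, we get
\begin{equation}\label{LZ}
\int_{t_0}^{t_1}\nu^\sharp(t,\xi)\,dt\le C_4\log D,\qquad
\int_{t_0}^{t_1}\nu(t,jk_c)\,dt\le\frac1{10}\log D\quad(j\ne0).
\end{equation}
The second bound holds because $|jk_c|/d^2\ge k_c(1+C_2\gamma)$ before $t_1$.

On $[t_1,t_2]$ the frequency $\xi=k_c$ is resonant. Put $\mathsf g=k_c\gamma\Psi(0)$ and $\varsigma(t)=-\frac12k_c\Delta'(k_c)(k-k_c)$. The function $\varsigma$ decreases at a rate $\asymp1/R$ from a value larger than $2\mathsf g$ to $0$. The \emph{reduced system} is
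\begin{equation}\label{red}
i\dot a=-2\varsigma a+\mathsf gb,\qquad i\dot b=-\mathsf ga .
\end{equation}

\step{Claim III.} There is a solution of \eqref{red} such that $\eta(t)=\max_{[t_1,t]}|a|$ satisfies
\[
D^{-C}\le\eta(t_1)\le D^{-10},\qquad\eta(t_2)=\gamma^2\log^6D,\qquad |b|=|a| .
\]
When $\eta\ge\gamma^2$, we have $\eta=|a|$, $\dot\eta/\eta=(1+o(1))\mathsf g$, $|(\arg a)'|\le C\gamma$ and $|(\arg a)''|\le C\gamma^2$. For $t_1\le t'\le t\le t_2$, the propagator of \eqref{red} from $t'$ to $t$ is $O(\eta(t)/\eta(t'))$. The same holds for the propagator of $\cL$ in $\nrm\cdot_*$, for all $\xi\in k_c\bbZ$ and $\chi\in[0,1]$.

\begin{proof}
Substitute $(a,b)=e^{i\int\varsigma}(z,i\bar z)$ and $\alpha_\pm=\operatorname{Re}z\pm\operatorname{Im}z$. This gives the real system
\[
\dot\alpha_+=(\mathsf g+\varsigma)\alpha_-,\qquad\dot\alpha_-=(\mathsf g-\varsigma)\alpha_+ ,
\]
whose solutions span all solutions of \eqref{red}. While $\varsigma>\mathsf g$, the quantity $\alpha_-^2+\frac{\varsigma-\mathsf g}{\varsigma+\mathsf g}\alpha_+^2$ is nonincreasing. Since $\gamma(t_2-t_1)\lesssim1$, the propagator is then $O(1)$. So is its inverse, since the determinant is one.

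Choose the solution with $\alpha_+=\alpha_->0$ at the time when $\varsigma=\mathsf g$. From then on the coefficients are nonnegative. Hence both components increase, their ratio and its inverse are $O(1)$, and a multiple of this solution dominates any other one componentwise. This gives the propagator bound, also if the system is multiplied by $\chi$. Next,
\[
\frac d{dt}\log(\alpha_+\alpha_-)\ge2\sqrt{\mathsf g^2-\varsigma^2},
\]
so the total growth is at least $e^{\gamma^2R/C}\ge D^{11}$ if $C_1$ is large. We normalize the solution at $t_2$. During the last $\gamma^{-1}\sqrt{\log D}$ units of time, $\varsigma=o(\mathsf g)$. The Riccati equation for $\alpha_-/\alpha_+$ shows that this ratio is $1+o(1)$ on the second half of that interval, which contains all times with $\eta\ge\gamma^2$. The assertions on $\eta$ and $\arg a$ follow.

We turn to $\cL$. The case $\xi=0$ is trivial, and $|\xi|\ge2k_c$ follows from Claim II. For $\xi=k_c$, remove the phase $\chi k_cU(0)\int d^{-1}$. Let $\mathsf b_\ell=\beta_-/\gamma$ and $\mathsf c=\pi^{-1}\beta_+K_0(k_c|y|)$. Then
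\[
\mathcal C=\gamma\,\mathsf c\otimes\mathsf b_\ell+O(\gamma\ell),\qquad\langle\mathsf c,\mathsf e\rangle=\Psi(0).
\]
The generator on $(f_+,f_-)$ is thus $-i\chi(\mathcal H_0+\gamma\mathcal H_1(t))+O(\gamma^{4/3})$, with $\mathcal H_0=k_cH_{k_c}\oplus0$, $\mathcal H_1=O(1)$ and $\dot{\mathcal H}_1=O(\gamma)$. Zero is isolated in the spectrum of $\mathcal H_0$. A change of unknown $I+\gamma Z(t)$, with $Z=O(1)$ and $\dot Z=O(\gamma)$ independent of $\chi$, therefore removes the blocks between $\ker\mathcal H_0$ and its complement up to $O(\gamma^2)$. The block on the complement is self-adjoint. The block on the kernel is \eqref{red} on the span of $\mathsf e,\mathsf b_\ell$, and zero on the rest. Duhamel's formula absorbs the errors, because $\gamma^{4/3}(t_2-t_1)\lesssim\gamma^{1/3}$.
\end{proof}

\noindent From now on, $a(t)$ includes the phase factor $\exp(-ik_cU(0)\int d^{-1})$.

\step{4. An approximate solution.} We use finite sums $w=\sum_jw_j(t,X,y)e^{ij\varphi}$, evaluated at $X=x_1/L$ and $\varphi=k_cx_1$. Fix a cutoff $\chi(X)$ which equals $1$ on $[-3,3]$ and is supported in $[-4,4]$, with $\sqrt\chi$ and $\sqrt{1-\chi}$ smooth. Fix $\rho(X)$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$.

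Let $\cN(w,w')=\bu[w]\cdot\nb w'$. Let $\cN^0$ and $\bu^0$ be the \emph{frozen} operators, in which $\rd_1$ is replaced everywhere by $k_c\rd_\varphi$. They act pointwise in $X$. The frozen linearization at $\chi F$ is $\cL$, with $\xi=jk_c$ on the mode $j$ and $\chi=\chi(X)$.

Take a smooth $\omega(y)\in[\gamma,\ell]$ with $|\omega'|\le1$, equal to $\ell$ for $|y|\le2\ell$ and to $\gamma$ for $|y|\ge4\ell$. Define
\[
\nrm w_n=\sum_j\sum_{i+i'\le n}\big\Vert\tb^{-1}(\gamma\rd_X)^i\omega^{i'}\rd_y^{i'}w_j\big\Vert_{(L^2\cap L^\infty)_XL^2_y},\qquad
[w]_n=\sup_{[t_1,t_2]}\frac{\nrm{w}_n}{\eta(t)} .
\]
We drop the index $n$. An inequality then means that for each $n$ on the left it holds with some $n'$ on the right. Constants and powers of $\log D$ may depend on $n$ and on the number of modes, but powers of $R$ may not. Only finitely many steps will be taken, so this loss of derivatives is harmless.

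A \emph{regular wave of size $S$} is a function $\beta_+^2w_++w_-$ supported in $|X|\le2$, where all derivatives $(\gamma\rd_X)^i\rd_y^{i'}w_+$ are $O(S\eta)$, and $w_-$ is supported in $y\in I_-$ with $[w_-]\lesssim S$.

\step{Claim IV.} There is a real $\Theta^a$ on $[t_0,t_2]$ which solves \eqref{E} with $v=0$, up to an error at most $D^{-N}$ in $H^N(\bbR^2)$, and has the following properties.
\begin{enumerate}
\item[(a)] It is supported in $|X|\le4$, $|y|\le3/\iota$. For $|X|\le3$ it equals $F$ unless $y\in\supp F'$.
\item[(b)] On $[t_0,t_1]$, the modes of $\Theta^a-\chi F$ are at most $D^{-1/3}$ in $H^N_{X,y}$, and the nonzero modes are at most $D^{-9}$.
\item[(c)] On $[t_1,t_2]$, $\Theta^a=\chi F+W_0+W_1+W_2+W_3$. Here $W_0$ is a zero mode of size $D^{-1/3}$ in $H^N_{X,y}$, $W_1$ and $W_2$ are regular waves of sizes $1$ and $\gamma^{1/3}$, and $[W_3]\lesssim\gamma^{2/3}$. For $|y|\le3$,
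\begin{equation}\label{wave}
\bu^0_2[W_1]=\rho(X)\operatorname{Re}\big(ik_ca\Psi e^{i\varphi}\big)+O(\gamma\eta),
\end{equation}
with all derivatives in $\varphi$, and with all derivatives in $y$ when $|y|\ge\frac12$.
\end{enumerate}

\begin{proof}
\emph{Product estimates.} The operators $\mathcal T=kG_k$ and $\mathcal T=\rd_yG_k$ are bounded on $L^2$, and the $i$-th derivatives of their kernels are $O(|y|^{-1-i})$, uniformly in $k$. Use a partition of unity at the local scale $\omega$ for the near part, and Schur's test for the far part. This gives
\[
\nrm{\omega^i\rd_y^i\mathcal Tw}_{L^2}\lesssim\sum_{i'\le i}\nrm{\omega^{i'}\rd_y^{i'}w}_{L^2}.
\]
By Sobolev embedding at scale $\omega$, and since $kG_k$ is bounded from $L^2$ to $L^\infty$ for bounded $k$,
\begin{equation}\label{sup}
|\bu_2^0[w]|\lesssim\nrm w,\qquad|\bu_1^0[w]|\lesssim\gamma^{-1/2}\nrm w ,
\end{equation}
and the same holds for the scaled derivatives. Since $\eta\lesssim\gamma^2$,
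\begin{equation}\label{prod}
[\cN^0(w,w')]\lesssim\gamma[w][w'],\qquad[\cN^0(w,w')]\lesssim\gamma^{4/3}[w]S\quad\text{if $w'$ is regular of size $S$}.
\end{equation}
The symbols of $\mathcal T$ at $k$ and $k'$ differ by at most $C\min(1,|k-k'|/|\xi_2|)$. So the difference of the two operators maps $L^2_y$ to $L^2_y\cap L^\infty_y$ with norm $C|k-k'|^{1/2}$, when $|k-k'|\le1$. Thus $|\bu[w]-\bu^0[w]|\le L^{-1/2}R^{O(1)}\nrm w$. Interpolating with the bounds on higher scaled derivatives, we get on $[t_0,t_2]$
\begin{equation}\label{slow}
\nrm{(\cN-\cN^0)(w,w')}\le D^{-1/2}R^{O(1)}\nrm w\nrm{w'} .
\end{equation}
The term $\sh yL^{-1}\rd_Xw$ is smaller still. We refer to these two terms as slow errors.

\emph{The zero mode.} $\cN^0$ vanishes on pairs of zero modes. Starting from $\chi F$, iterate
\[
\rd_t\Theta^{(i+1)}=-\sh y\rd_1\Theta^{(i)}-\cN(\Theta^{(i)},\Theta^{(i)}),\qquad\Theta^{(i+1)}(t_1)=\chi F.
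\]
By \eqref{slow}, each step gains $D^{-1/2}R^{O(1)}$. We obtain $\chi F+W_0$ on $[t_0,t_2]$, with $\nrm{W_0}\le D^{-1/2}R^{O(1)}$ and an error as small a power of $D$ as we wish. This error is set aside. The interactions with $W_0$ will be counted among the slow errors.

\emph{Two regular waves.} Let $h$ be supported in $|X|\le2$, $y\in I_-$. We solve $\cL w\approx h$ on $[t_1,t_2]$, mode by mode, after removing the phase $jk_cU(0)\int d^{-1}$. For $j=1$, solve
\[
i\dot a_1=-2\varsigma a_1+k_c\Psi(0)\textstyle\int w_-\,dy,\qquad\dot w_-=ik_c\Psi(0)a_1\beta_-^2+h .
\]
This is \eqref{red} with a source, for $a_1$ and $\gamma^{-1}\int w_-$. With $\Pi$ the projection onto $\mathsf e^\perp$, put
\[
w=\beta_+(a_1\mathsf e+f_1)+w_-,\qquad f_1=-H_{k_c}^{-1}\Pi\Big((H_k-H_{k_c})a_1\mathsf e+\mathsf c\textstyle\int w_-\Big).
\]
For $j\ge2$, take $\dot w_-=h$, $a_1=0$ and $f_1=-H_{jk_c}^{-1}\big(\pi^{-1}\beta_+K_0(jk_c|y|)\big)\int w_-$. For $j=0$, take $\dot w_-=h$ and $w=w_-$. Negative modes are obtained by conjugation.

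With zero data at $t_1$, Claim III shows that $w$ is regular of size $S=\gamma^{-1}[h]$. We have $f_1=O(\gamma S\eta)$ and $\dot f_1=O(\gamma^2S\eta)$. The terms that we neglected are $U-U(0)$ and $\beta_-^2G_kw_-$ on $I_-$, which cost $\gamma^{4/3}$, and terms which cost at most $\gamma\ell=\gamma^{5/3}$. Thus $[\cL w-h]\lesssim\gamma^{4/3}S$, and the part outside $I_-$ is $O(\gamma^{5/3}S)$.

The same recipe with $h=0$ and the solution of Claim III, multiplied by $\rho$, defines $W_1$ after taking the real part. It satisfies \eqref{wave}. Since $\cN^0(W_1,W_1)$ is $O(\gamma^2)$ outside $I_-$, the resulting error is a function of size $\gamma^{4/3}$ supported in $|X|\le2$, $y\in I_-$, plus $O(\gamma^{5/3})$. We remove the first part by the recipe, which defines $W_2$. By \eqref{prod} and \eqref{slow}, the remaining error satisfies $[h]\lesssim\gamma^{5/3}$.

\emph{Further corrections.} With zero data at $t_1$, we have
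\begin{equation}\label{inv}
[\cL^{-1}h]\lesssim\gamma^{-1}[h].
\end{equation}
Without derivatives this is Claim III. The commutator with $\gamma\rd_X$ is $O(\gamma)$. For $i\ge1$, apply $\omega^i\rd_y^i$ and keep only the multiplication operator on the left; its propagator is unitary. The other terms are $O(\gamma)$ times norms with fewer $y$-derivatives. For the commutator this follows from $\omega^{i'}|U^{(i')}|\lesssim\gamma$. For $\omega^i\rd_y^i(F'kG_kw)$ it follows because $G_k$ gains one derivative, $\omega=\gamma$ on $I_+$, and $\nrm{\beta_-}_{L^2}=\gamma$. Induction and $t_2-t_1\lesssim\gamma^{-1}$ give \eqref{inv}.

Suppose that the current error satisfies $[h]\lesssim\gamma^{1+\sigma}$ with $\sigma\ge\frac23$, and let $z=-\cL^{-1}h$. By \eqref{prod} and \eqref{slow}, every new error created by $z$ is $O(\gamma^{4/3+\sigma})$, except possibly $\bu_2^0[W_1]\rd_yz$. For $|X|\le2$, $z$ is supported in $\supp F'$. On $I_-$ this term is acceptable because $\omega=\ell$, and in the far zone $\bu^0_2[W_1]$ is exponentially small. To remove it on $I_+$, let
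\[
\zeta=\rho\operatorname{Re}\big(a\Psi V^{-1}e^{i\varphi}\big),
\]
cut off to a fixed small neighborhood of $I_+$. With $\mathcal D=\rd_t+(\sh y+\chi U/d)k_c\rd_\varphi$, \eqref{wave} gives
\begin{equation}\label{zeta}
\mathcal D\zeta=\bu^0_2[W_1]+O(\gamma\eta)\quad\text{near }I_+ ,
\end{equation}
with all derivatives. We add $z-\zeta\rd_yz$ in place of $z$. Note that $[\zeta\rd_yz]\lesssim\gamma[z]$, and
\[
\cL(\zeta\rd_yz)=(\mathcal D\zeta)\rd_yz-\zeta\rd_y\big(h+F'\bu_2^0[z]\big)-\zeta(\sh+U'/d)k_c\rd_\varphi z+F'\bu^0_2[\zeta\rd_yz].
\]
By \eqref{zeta}, the first term cancels the bad one up to $O(\gamma^{2+\sigma})$. The others are $O(\gamma^{2+\sigma})$, because $\bu_2^0$ gains one derivative in $y$. So $\sigma$ increases by $\frac13$. Finitely many steps give the required accuracy, and $W_3$ is the sum of these corrections.

\emph{Earlier times.} On $[t_0,t_1]$, solve $\cL w=0$ backward from $W_1(t_1)$, which is $O(D^{-10})$. Correct the errors successively by $\cL^{-1}$, with zero data at $t_1$. By Claim II and \eqref{LZ}, each solution costs $D^{1/10}R^{O(1)}$ in a fixed Sobolev norm; derivatives are handled by Duhamel's formula. By \eqref{slow} and the smallness of $w$, each new error gains $D^{-1/2}R^{O(1)}$. The number of steps depends only on $N$, and (b) follows. Finally, all the operations above preserve the support properties in (a).
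\end{proof}

\step{5. Linear stability.} Let $u^a=(\sh y,0)+\bu[\Theta^a]$, and
\[
\mathcal S=\{|X|\le5,\ |y|\le4/\iota\}\setminus\{|X|<\tfrac52,\ \operatorname{dist}(y,\supp F')>\ell\}.
\]

\step{Claim V.} Let $n\in\{P,P+1\}$. Let $\tilde u$ be divergence-free with $\nrm{\tilde u}_{H^n}\le D^{-C_5}$, and let $z$ be a smooth solution, supported in $\mathcal S$, of
\[
\rd_tz+(u^a+\tilde u)\cdot\nb z+\bu[z]\cdot\nb\Theta^a=h
\]
on an initial subinterval of $[t_0,t_2]$. Then $\sup\nrm z_{H^n}\le D^{C_5}(\nrm{z(t_0)}_{H^n}+\sup\nrm h_{H^n})$.

\begin{proof}
\emph{High norms.} Let $D_t=\rd_t+u^a\cdot\nb$. Suppose that $Z_1,Z_2$ is a frame whose coefficients, their derivatives and the inverse frame are bounded by $R^{O(1)}$. Suppose also that on $\mathcal S$ the commutators $[D_t,Z_i]$ are combinations of $Z_1,Z_2$ with coefficients at most $\Gamma$, where $\Gamma\ge R^{-2}$. Let $\mathcal E^2$ be the sum of $\nrm z^2_{L^2}$ and the squared $L^2$ norms of all words of length $n$ in $Z_1,Z_2$ applied to $z$.

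The components of $\bu$ are skew-adjoint singular integrals. By Calder\'on's commutator estimate \cite{Ca}, $\nrm{[\bu,f]\nb}_{L^2\to L^2}\le R^{O(1)}\nrm{\nb f}_{L^\infty}$. The top order nonlocal term therefore contributes at most $R^{O(1)}\nrm z_{H^n}\nrm z_{H^{n-1}}$, as do all lower order terms. By interpolation,
\begin{equation}\label{high}
\dot{\mathcal E}\le C_n\Gamma\mathcal E+R^{O(1)}\big(\nrm z_{L^2}+\nrm h_{H^n}\big).
\end{equation}

On $[t_0,t_1]$, both $u_2^a$ and $\rd_1u^a$ are at most $D^{-1/3}R^{O(1)}$. So $Z_1=\rd_1$ and $Z_2=R^{-C}\rd_y$, with $C$ large, give $\Gamma=R^{-2}$.

On $[t_1,t_2]$ take $Z_1=\rd_1+(\rd_1\zeta)\rd_y$ and $Z_2=\omega\rd_y$. We claim that $\Gamma=C\gamma$. By \eqref{sup} we have $\omega|\rd_yu_1^a|\le C\gamma$ and $|\rd_1u_1^a|+|\rd_yu_2^a|\lesssim\gamma^{3/2}$. It remains to bound $(D_t\rd_1\zeta-\rd_1u_2^a)/\omega$ and $\omega'u_2^a/\omega$ on $\mathcal S$. For $|X|\ge2$ and in the far zone, $u_2^a$ and $\rd_1u_2^a$ are $O(\gamma^{8/3})$, and $\zeta=0$. Near $I_+$ the first numerator is $O(\gamma^{7/3})$ by \eqref{zeta}, and $\omega'=0$. Near $I_-$ it is $O(\gamma^2)$, while $\omega=\ell$. Thus both quantities are $O(\gamma^{4/3})$.

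Consequently the Gronwall factor in \eqref{high} is bounded on $[t_0,t_1]$, and at most $D^{C}$ on $[t_1,t_2]$.

\emph{The $L^2$ norm on $[t_0,t_1]$.} Let $\mathfrak m$ be the Fourier multiplier in $x_1$ with symbol $\exp(-\int_{t_0}^t\nu^\sharp)$. It takes values in $[D^{-C_4},1]$ and is $k_c$-periodic, and its logarithm is Lipschitz with constant $R^{O(1)}$. Considering $|\xi'|\le D$ and $|\xi'|>D$ separately, we find
\[
\Big|\frac{\mathfrak m(\xi+jk_c+\xi'/L)}{\mathfrak m(\xi)}-1\Big|\le R^{O(1)}L^{-1}(1+|\xi'|)^{C_4+2}.
\]
Thus $\mathfrak m$ almost commutes with $\chi(X)$, and multiplication by a coefficient from Claim IV(b) stays small after conjugation by $\mathfrak m$. Let $\rd_t+\mathcal M_0$ and $\rd_t+\mathcal M_1$ be $\tb^{-1}\cL\tb$ with $\chi=0$ and $\chi=1$. Put $\rho_0=\sqrt{1-\chi}$ and $\rho_1=\sqrt\chi$. Then $f=\mathfrak mz/\tb$ satisfies
\[
\rd_tf+\nu^\sharp f+\sum_{i=0,1}\rho_i^2\mathcal M_if=f^{\rm err},\qquad
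\nrm{f^{\rm err}}_{L^2}\le R^{O(1)}\big(D^{-1/3}\nrm{\mathfrak mz}_{H^1}+D^{-C_5}\nrm z_{H^1}+\nrm h_{L^2}\big).
\]
Apart from the explicit differential operators in $\mathcal M_i$, the operator-valued symbols $Q$, $\rd_tQ$, $\nu^\sharp$ and $\mathcal M_i$ are $\frac12$-H\"older in $\xi$ with constant $R^{O(1)}$. Their commutators with $\rho_i(x_1/L)$ are therefore at most $L^{-1/2}R^{O(1)}$. Since $\rho_0^2+\rho_1^2=1$, the derivative of $\langle Qf,f\rangle$ equals, up to errors of the same form,
\[
\sum_i\big\langle(\rd_tQ-Q\mathcal M_i-\mathcal M_i^*Q-2\nu^\sharp Q)\rho_if,\rho_if\big\rangle\le0,
\]
where the sign comes from Claim II. Now use $\nrm{\mathfrak mz}_{H^1}\le CD^{1/4}\nrm{\mathfrak mz}_{L^2}+D^{-(n-1)/4}\nrm z_{H^n}$. We obtain
\[
\sup\nrm z_{L^2}\le D^{C_4}R^{O(1)}\Big(\nrm{z(t_0)}_{L^2}+\sup\nrm h_{L^2}+(D^{-n/4}+D^{-C_5})\sup\nrm z_{H^n}\Big).
\]
For $P\ge4C_4+8$, this and \eqref{high} prove the claim on $[t_0,t_1]$.

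\emph{The $L^2$ norm on $[t_1,t_2]$.} Estimate $f=z/\tb$ directly. The weight contributes $|u^a_2\tb'|/\tb\lesssim\gamma^{4/3}$. Up to $O(\sqrt\iota)$, the term $\chi F'\bu_2[z]$ gives the operator $\chi(\beta_+-\beta_-)\bu_2\beta$. Its symmetric part consists of the coupling $dk\,\mathcal C$, of norm at most $C\gamma$, and a negligible commutator with $\chi$.

The terms with $\rd_1\chi$ and $W_0$ are negligible. We have $|\nb W_3|/\tb\lesssim\gamma^{2+\frac23-\frac32}=\gamma^{7/6}$. For $W=W_1+W_2$, $|\nb W|/\tb$ is $O(\eta)$ on $I_+$ and $O(\eta\ell^{-3/2})$ on $I_-$. On the other hand,
\[
\nrm{\bu[z]}_{L^2(\bbR\times I_-)}\lesssim\nrm z_{L^2(|y|<1/2)}+\ell^{1/2}\nrm z_{L^2}\lesssim\ell^{1/2}\nrm f_{L^2},
\]
so this term costs $\eta/\ell\lesssim\gamma^{4/3}$. Altogether,
\[
\frac d{dt}\nrm f_{L^2}\le C\gamma\nrm f_{L^2}+R^{O(1)}\big(D^{-C_5}\nrm z_{H^1}+\nrm h_{L^2}\big).
\]
The Gronwall factor is $D^C$. With \eqref{high}, this proves the claim for $C_5$ large.
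\end{proof}

\step{6. Choice of the initial data.} We define $\vartheta_0$ by solving \eqref{plane} with $v=0$ backward from $\Theta^a(t_0)$. In the coordinates $x'=M^{-1}x$ the linear flow disappears, and the velocity is given by a multiplier of norm at most $|M|$. Before $t_0$ we have $|\mu|\le2B^3$, so $|M|\le CDR^{-C_3}B^3$. At $t_0$, the $H^3$ norm of $\vartheta$ in $x'$ is at most $R^C/D$, with $C$ independent of $C_3$. Here we used Claim IV(b) and the fact that three derivatives cost $L^3=D^6$ on the nonzero modes.

Choose $C_3$ so that the product of these two bounds is at most $R^{-2}$. The original time interval has length at most $1$. By the standard energy estimates, the solution exists back to time $0$, its $H^3$ norm at most doubles, and its particles move by at most $CR^{-2}$ in $x'$. The tame estimates bound $\nrm\vartheta_{H^{P+2}}$ by $D^C$. They also show that up to $t_0$ the solution depends on a small drift in a Lipschitz way in $H^{P+1}$, with constant $D^C$. In particular $\nrm{\vartheta_0}_{H^3}\le D^{-1/2}$.

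The hole is the rectangle $\{|X|<\frac12,\ |y-y_*|<\frac1{10}\}$ at time $t_0$, transported to all times by the linear flow $M$. It is disjoint from $\supp\nb\vartheta$ before $t_0$, and from $\mathcal S$ afterwards. By cutting off its stream function near the hole and far away, we may replace a drift $v$ by one of size $D^C|v|$ in $H^{P+1}$. This does not change the solution as long as $\nb\vartheta$ stays away from these regions.

After $t_0$, apply Claim V with $n=P+1$ to $z=\Theta-\Theta^a$. Here $\tilde u=\bu[z]+v$, and $-h$ is the sum of $v\cdot\nb\Theta^a$ and the error of $\Theta^a$. While $z$ is small, particles move by $O(\gamma)\ll\ell$ in $y$ and by $R^{O(1)}\ll L$ in $x_1$. So $z$ stays supported in $\mathcal S$, by Claim IV(a). For $N$ large and $|v|\le D^{-C}$, a continuity argument gives
\begin{equation}\label{close}
\nrm{\Theta-\Theta^a}_{H^{P+1}}\le D^{-C_5-10}.
\end{equation}
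The difference $z=\Theta'-\Theta$ of two such solutions satisfies the equation of Claim V, with $\tilde u=\bu[\Theta'-\Theta^a]+v'$ and
\[
h=-\bu[z]\cdot\nb(\Theta-\Theta^a)-(v'-v)\cdot\nb\Theta.
\]
Take $n=P$ and absorb the first term by \eqref{close}. This proves $D^C$-stability.

\step{7. The flow in the hole.} In the hole, on $[t_1,t_2]$, Claim IV and \eqref{close} show that the field $\bar u$ becomes
\[
\dot x_1=\sh y+U/d+O(\gamma^{3/2}),\qquad\dot y=\operatorname{Re}(ik_ca\Psi e^{i\varphi})+O(\gamma^{1/3}\eta+D^{-1/4}).
\]
The errors obey the same bounds after applying $\rd_1$, and their $y$-derivatives are $O(\gamma^{7/6})$. Put
\[
\mathsf h=k_c\big(V'(y_*)\Psi(y_*)\eta\big)^{1/2},\qquad\tau=\int_{t_1}^t\mathsf h,\qquad\tau_1=\tau(t_2)\asymp\log^3D,\qquad\tau_0=\tau_1^{1/2}.
\]
By Claim III, $\tau=(2+o(1))\mathsf h/\mathsf g$ for $\tau\ge\tau_0$. We define $\lambda_*=1$ for $\tau\le\tau_0$, and $\lambda_*=e^{\tau-\tau_0}$ afterwards.

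Up to $\tau_0$, the deformation in the hole between any two times is at most $D^Ce^{C\tau_0}=\Lambda^{o(1)}$. Before $t_1$ this follows from Parts 5 and 6. After $t_1$, use the norm $|\delta x_1|+|\delta y|/(\gamma+\sqrt\eta)$, which grows at a rate at most $C(\gamma+\sqrt\eta)$. In the variables of \eqref{E}, trajectories move by $o(1)$ in $X$ and $y$. Those that start near $X=0$, $y=y_*$ therefore stay well inside the hole.

For $\tau\ge\tau_0$ let $w(t)=(\arg a)'+k_cU(0)/d$, so that $|w|\le C\gamma$ and $|\dot w|\le C\gamma^2$. Set
\[
q=\varphi+\arg a+\pi,\qquad p=\big(k_cV'(y_*)(y-y_*)+w\big)/\mathsf h .
\]
For $|p|\le10$, and with primes denoting $d/d\tau$, we obtain a weakly damped pendulum:
\begin{equation}\label{pend}
q'=p+\epsilon_1,\qquad p'=\sin q-\frac{1+o(1)}\tau\,p+\epsilon_2,\qquad\nrm{\epsilon_i}_{C^1_{q,p}}\le C\tau^{-2}.
\end{equation}
The damping coefficient is $\dot{\mathsf h}/\mathsf h^2$.

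\emph{The central trajectory.} The flow exits the squares $|q\pm p|\le1/\tau$ through the sides $|q+p|=1/\tau$ and enters through the other two. By the usual shooting argument, some trajectory stays in these squares for $\tau_0\le\tau\le\tau_1$. Let $\ba$ be its initial point, and let $e$ be the initial direction which becomes $\delta q=\delta p$ at $\tau_0$.

Where $|q|\le c_0$, with $c_0$ a small constant, the cone $|\delta p-\delta q|\le|\delta q|/4$ is invariant for the linearized flow and for differences of trajectories. Where $q=o(1)$, vectors in the cone grow like $e^{(1+o(1))\tau}$, and no vector grows faster. In the original variables $|\nb\Phi(t,\ba)e|$ is thus $\lambda_*\Lambda^{o(1)}$. For $\tau\ge\tau_0$ its logarithmic derivative lies between $\frac12\kappa R\mathsf h$ and $2\kappa R\mathsf h$. When its size exceeds $\Lambda^{9/20}$, we have $\frac25\le\mathsf h/\mathsf h(t_2)\le1$. Since $|\nb\bar u|\le D^C=\Lambda^{o(1)}$, this proves (i).

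\emph{Trajectories that leave.} At $\tau_0$, the segment $\ba+le$, $|l|\le\Lambda^{-\sigma}$, has become a tiny curve tangent to the cone. Let $\tau_e$ be the first time at which the trajectory $l$ is at distance $1/\tau_1$ from the central one. If this happens, then $\lambda_*(\tau_e)|l|=\Lambda^{o(1)}$. We claim that all later deformations along this trajectory are $e^{o(\tau_1)}=\Lambda^{o(1)}$.

The energy $E=p^2/2+\cos q-1$ satisfies
\[
E'=-(1+o(1))p^2/\tau+\epsilon_3,\qquad|\epsilon_3|\le C\tau^{-2},\qquad E(\tau_e)\le C\tau_e^{-2}.
\]
The trajectory moves away along the cone and reaches $|q|=c_0$ within time $C\log\tau_1$. By then $E\le-1/(C\tau_e)$. As long as $E\ge-1$, each later oscillation lasts at most $C\log(2/|E|)$ and lowers $E$ by at least $1/(C\tau_1)$. For fixed $E_0\in(0,\frac12)$, the level $-E_0$ is therefore reached within time $C\tau_1E_0\log(1/E_0)+C\log\tau_1$. After that $E\le-E_0/2$.

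In this region the exact pendulum has action-angle variables, so its time-$n$ map has derivative at most $C(E_0)n$. For large $D$ the same holds for \eqref{pend}, with an extra factor $2$. The logarithm of the deformation, divided by $\tau_1$, is thus at most
\[
CE_0\log(1/E_0)+n^{-1}\log(2C(E_0)n)+o(1).
\]
Letting $n\to\infty$ and then $E_0\to0$ proves the claim, and with it the first estimate in (ii).

The second estimate follows from the cone property until the first of the two trajectories leaves. After that, the inverse deformation along this trajectory is also $\Lambda^{o(1)}$, and $\nrm{\bar u}_{C^2}\le\Lambda^{o(1)}$. By Duhamel's formula backward in time, the distance can shrink only by a factor $\Lambda^{o(1)}$.

For (iii), the change of $\bar u$ moves the segment at $\tau_0$ by at most $\Lambda^{o(1)}\nu$. Repeat the shooting argument along this segment, with squares of size $\Lambda^{o(1)}\nu$ centered on the old central trajectory. This gives a new central trajectory, and the rest is unchanged. The Key Lemma is proved.\qed

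\section{Large deformation}\label{sec:def}

Let $\theta_0$ be $K$-stable on $\bbT^2$, and let $\theta$ be its solution without drift. A \emph{site} is a particle trajectory $\ba(t)$ of $\theta$ with $B(\ba(t),1/K)\subset\Omega_t$. Its \emph{deformation} $M(t)$ is the derivative of the flow along it.

\begin{lemma}[Gluing]\label{lem:glue}
Let $\theta_0$ be $K$-stable, $K\ge2$, with a site $\ba$ of deformation $M$. Let $\vartheta_0$ be $K$-stable relative to $M$, with hole $\Omega'$. There is an absolute $C$ such that for $r\le K^{-C}$ the datum
\[
\theta_0+r\vartheta_0\big((\cdot-\ba(0))/r\big)
\]
is $r^{-C}$-stable with hole $\ba(t)+r\Omega'_t$. In the variable $(x-\ba(t))/r$, the velocity of its solution without drift has the form in \eqref{plane} on $B(0,2K)$, where $\vartheta$ solves \eqref{plane} and $\nrm v_{C^m(B(0,2K))}\le r^{1/2}$.
\end{lemma}

\begin{proof}
Consider a drift of size $\nu\le r^2$ outside the new hole. Write the solution as $\theta^{\rm out}+r\vartheta(t,(x-\ba(t))/r)$, where both parts are transported by the total velocity. While $\supp\vartheta\subset B(0,2K)$, the inner part induces a velocity of size $K^Cr^3$ in $C^m$ outside $\Omega_t$. Hence $\theta^{\rm out}$ is constant on $\Omega_t$, and $\nrm{\theta^{\rm out}-\theta}_{L^2}\le K^C(\nu+r^3)$.

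If a function is constant on $B(\ba,1/K)$, any fixed derivative of its velocity on $B(\ba,1/2K)$ is bounded by $K^C$ times its $L^2$ norm. By Taylor's formula, $\vartheta$ therefore solves \eqref{plane} with a drift of size $K^C(r+\nu/r)$. This drift includes the smooth difference between the periodic and the planar kernel. Stability of $\vartheta_0$ closes the continuity argument.

For two drifts differing by $\nu'$, let $Z_{\rm out}$ and $Z_{\rm in}$ be the suprema of the $L^2$ differences of $\theta^{\rm out}$ and of $\vartheta$. The same estimates give
\[
Z_{\rm out}\le K^C(\nu'+r^3Z_{\rm in}),\qquad Z_{\rm in}\le K^Cr^{-1}(\nu'+Z_{\rm out}+r^3Z_{\rm in}).
\]
Hence both are at most $r^{-C}\nu'$.
\end{proof}

The first large deformation comes from nested layers which each add a small strain, as in \cite{BL,EJ,CM}. We need no bound on the resulting stability constant.

\begin{lemma}\label{lem:start}
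Let $\bar\theta_0$, $\mathcal U$, $\epsilon$ be as in Theorem \ref{thm:main}. For all large $D$, with $T=B^{-1/2}$, there is a datum which is $\epsilon$-close to $\bar\theta_0$ in $H^2\cap C^1$, equals $\bar\theta_0$ outside $\mathcal U$, and is $K$-stable on $[0,T]$ for some $K$. Its hole lies in $\mathcal U$, and it has a site with $D$-admissible deformation.
\end{lemma}

\begin{proof}
For small $T$, the standard estimates show that $\bar\theta_0$ is stable, with a smaller ball as its hole. Take the trajectory of the center as a site. Let $C'\ge1$ bound twice the velocity gradient.

Fix a nonzero $f_0\in C_c^\infty(\bbR^2)$ which is odd in each variable, vanishes near the axes, and satisfies $x_1x_2f_0\le0$. For $j_*\ge1$, put $f=\int_{-1}^{j_*}f_0(e^jx_1,e^{-j}x_2)\,dj$ and $f_\lambda=f(x_1/\lambda,\lambda x_2)$. For $-1\le\log\lambda\le j_*$,
\[
\nb u[f_\lambda](0)=\diag(G,-G),\qquad G=-\frac3{2\pi}\int\frac{x_1x_2}{|x|^5}f_\lambda\in[c_1,c_2],\qquad\int\frac{|f_\lambda|}{|x|^3}\le C .
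\]
The constants are absolute, because the contribution of the index $j$ is $O(e^{-3|j-\log\lambda|})$ and has a good sign. Choose $\kappa=4\log D/(c_1T)$, $j_*=3c_2\kappa T+1$, and $\alpha=\kappa/n$ with $n$ large.

We glue $n$ layers, one inside the other. Factor the current deformation as in \eqref{QR}, and let $\mathfrak a=\dot\lambda/\lambda$ and $\sh=\lambda^2\dot\mu$. We show by induction that after $i$ layers, with $\sigma=i\alpha$,
\begin{equation}\label{ind}
\tfrac12c_1\sigma-C'\le\mathfrak a\le2c_2\sigma+C',\qquad|\sh|\le2C'(1+\sigma T)^{C}.
\end{equation}
The next layer is $\vartheta_0=\alpha f(x_1+\mu(T)x_2,x_2)$. For $\alpha$ small depending only on $D$, it is stable relative to $M$, and its hole is the image under $M$ of a small disc. Without drift it stays even, so the origin is a trajectory. It is carried by the linear flow up to $O_D(\alpha^2)$ in $H^3$. In the frame $\mathcal O(t)$ it thus appears as $\alpha f_\lambda(x_1+\varsigma x_2,x_2)$, where by \eqref{ind}
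\[
|\varsigma|=\lambda^2|\mu(T)-\mu(t)|\le\varsigma_*:=\frac{CT\sup|\sh|}{1+\sigma T}=o(1)\qquad(D\to\infty).
\]
Apply Lemma \ref{lem:glue} with $r$ very small, and take as the new site the trajectory from the same initial point. In this frame, the velocity gradient at the site changes by $\alpha\diag(G,-G)+O(\alpha\varsigma_*)+O_D(\alpha^2)$.

The angle of $Me_1$ changes by an amount $\phi$ with $\dot\phi=-2\mathfrak a\phi+O(\alpha\varsigma_*)+O_D(\alpha^2)$. Hence $|\phi|\le C\alpha\varsigma_*T/(1+\sigma T)+O_D(\alpha^2)$. To first order, turning the frame by $\phi$ changes $\mathfrak a$ by $\sh\phi$, and $\sh$ by $-4\mathfrak a\phi$. In total, $\mathfrak a$ increases by $\alpha(G+o(1))$, and $\sup|\sh|$ increases by at most
\[
\frac{C\alpha T}{1+\sigma T}\sup|\sh|+O_D(\alpha^2).
\]
Summing these bounds proves \eqref{ind}, since $n\alpha^2\to0$.

After $n$ layers, $c_1/4\le\mathfrak a/\kappa\le3c_2$, $\lambda\ge1$, $\lambda(T)\ge D$, and $|\dot MM^{-1}|\le C\kappa\le B$. So $M$ is admissible, with an absolute $C_0$. The layers have disjoint supports, and each has norm at most $C_D\alpha$ in $H^2\cap C^1$. Their sum has norm at most $C_D\alpha\sqrt n$, which tends to zero as $n\to\infty$.
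\end{proof}

\begin{proposition}\label{prop:iter}
Let $\bar\theta_0,\mathcal U,\epsilon,\delta$ be as in Theorem \ref{thm:main}. There are $\Lambda_j\to\infty$ and data $\theta_0^{(j)}$, equal to $\bar\theta_0$ outside $\mathcal U$ and $\epsilon/2$-close to it in $H^2\cap C^1$, with the following properties. The datum $\theta^{(j)}_0$ is $\Lambda_j^{o(1)}$-stable on an interval $[0,T_j]\subset[0,\delta]$, with hole in $\mathcal U$. Its velocity satisfies (ii) and (iii) of the Key Lemma, with $\Lambda=\Lambda_j$ and with every $D^{\pm C}$ replaced by $\Lambda_j^{\pm o(1)}$.
\end{proposition}

\begin{proof}
Start with Lemma \ref{lem:start}, with $\epsilon/4$ and a large $D_1$, and let $K_0$ be the stability constant. At step $j$, apply the Key Lemma with $D=D_j$ to the deformation of the current site. Glue the resulting layer by Lemma \ref{lem:glue}, at a scale $(K_{j-1}D_j)^{-C}$. The new datum is $K_j$-stable with $K_j\le(K_{j-1}D_j)^C$. By (i), we may continue with $D_{j+1}=\Lambda_j^{9/10}$.

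The $j$-th layer has norm at most $CD_j^{-1/2}$ in $H^2\cap C^1$, and these norms sum to less than $\epsilon/4$. Since $\log D_{j+1}\asymp\log^3D_j$, the numbers $\log D_j$ grow doubly exponentially. Therefore
\[
\log K_j\le C^j(\log K_0+\log D_j)=o(\log^3D_j)=o(\log\Lambda_j).
\]
In particular, the scale of the last layer is $\Lambda_j^{-o(1)}$, so (ii) and (iii) hold in the coordinates of the torus.
\end{proof}

\section{Nonexistence}\label{sec:non}

We deduce Theorem \ref{thm:nonexist} from Theorem \ref{thm:main}. The following weak--strong estimate uses the same computation as the conservation of the Hamiltonian for $L^3$ solutions \cite{IV}.

\begin{proposition}\label{prop:ws}
Let $\bar\theta$ be a smooth solution on $[0,T]$, and let $\theta\in L^3((0,T)\times\bbT^2)$ be a weak solution with $\theta_0\in L^2$. Then $\nrm{\theta(t)-\bar\theta(t)}_{H^{-1/2}}\le C(\bar\theta)\nrm{\theta_0-\bar\theta_0}_{H^{-1/2}}$ for almost every $t$.
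\end{proposition}

\begin{proof}
Means are conserved and do not affect the velocity, so assume that they vanish. Let $z=\theta-\bar\theta$, $\psi=(-\Delta)^{-1/2}z$ and $\bar u=u[\bar\theta]$. Since $\theta u[\theta]\in L^{3/2}$ and $\nb\psi\in L^3$, mollification justifies the integrated form of
\[
\frac12\frac d{dt}\nrm z^2_{\dot H^{-1/2}}=\int(z\bar u+\theta\nb^\perp\psi)\cdot\nb\psi=\frac12\int\psi\,\big[(-\Delta)^{1/2},\bar u\cdot\nb\big]\psi .
\]
The commutator has order one, so the right side is at most $C(\bar\theta)\nrm z_{\dot H^{-1/2}}^2$. Gronwall's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonexist}]
Fix $\mathcal U$, $s$, $p$ and an integer $n$. Let $\mathcal F$ be the set of $\theta_0\in H^2$ which admit an $L^3$ weak solution on $(0,1/n)$ with $\int_0^{1/n}\nrm\theta_{W^{s,p}(\mathcal U)}\,dt\le n$. We show that $\mathcal F$ is nowhere dense.

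Smooth functions that are constant near a point $x_0\in\mathcal U$ are dense in $H^2$. Indeed, let $\theta$ be smooth, and let $\chi_i$ be logarithmic cutoffs at $x_0$, so that $\chi_i$, $\nb\chi_i$ and $|x-x_0|\nb^2\chi_i$ tend to zero in $L^2$. Then $\chi_i(\theta-\theta(x_0))\to0$ in $H^2$.

By Theorem \ref{thm:main}, every open subset of $H^2$ therefore contains a smooth datum whose solution satisfies $\int_0^{\delta^*}\nrm\theta_{W^{s,p}(\mathcal U)}\,dt>n$ for some $\delta^*\le1/n$. This datum is not in the closure of $\mathcal F$. Otherwise, Proposition \ref{prop:ws}, weak lower semicontinuity of the norm and Fatou's lemma would bound the integral by $n$.

Remove the union of the sets $\mathcal F$ over all $n$, all rational $s,p$ with $sp>1$, and a countable base of balls. What remains is residual, and the Sobolev inclusions on a ball give the conclusion for all $s,p$. Both $H^s$ with $s>\frac12$ and $C^\alpha$ with $\alpha>0$ embed into $L^3$ and into some $W^{s',p}$ with $s'p>1$. This gives the nonexistence statements.

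In $H^2\cap C^1$, take $x_0$ to be a critical point of $\theta$. Then $\chi_i(\theta-\theta(x_0))\to0$ in $H^2\cap C^1$ for ordinary cutoffs, and the same argument applies with $\mathcal U=\bbT^2$.
\end{proof}

\section{Norm inflation for smooth data}\label{sec:inf}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\theta^{(j)}_0$ from Proposition \ref{prop:iter}, with $j$ large. Write $\Lambda=\Lambda_j$ and $T=T_j$. In this section $Q$ denotes quantities of size $\Lambda^{o(1)}$, which may change from line to line.

\step{1. The perturbation.} Fix $\sigma>0$ with $20\sigma<s-\frac1p$, and put $r=\Lambda^{-\sigma}$ and $b=r^{20}$. Let $g=1+\sigma/C_*$, where $C_*$ is a large absolute constant. Choose a bump $0\le\phi\le1$ of Gevrey class $g$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. With $\ba,e$ from the Key Lemma, set
\[
\theta_0=\theta_0^{(j)}+w_0,\qquad w_0(\ba+le+ne^\perp)=b\,\phi(l/r)\,\phi(n/r^2).
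\]
Then $\nrm{w_0}_{H^2\cap C^1}\le Cbr^{-4}<\epsilon/2$.

Write the smooth solution as $\theta^{\rm out}+w$, with both parts transported by the total velocity. We work on an interval on which it exists and $\supp w$ stays in $\Omega_t^\circ$. We shall bound all derivatives of $w$, and show that its support stays strictly inside $\Omega^\circ_t$. Since $\theta^{\rm out}$ is bounded in $H^3$ by stability, the interval then extends to $[0,T]$.

Outside the hole, $u[w]$ is at most $Qb$ in $C^m$. So $\theta^{\rm out}$ is constant on $\Omega_t$, and $\nrm{\theta^{\rm out}-\theta^{(j)}}_{L^2}\le Qb$. On the hole, split the kernel of $(-\Delta)^{-1/2}$, as in Ewald summation, into
\[
\mathcal K(x)=\frac{\operatorname{erfc}(|x|/\rho)}{2\pi|x|}
\]
and a real analytic remainder. The number $\rho=1/Q$ is fixed below. The total velocity is $\bar u+\nb^\perp\mathcal K*w$, where $\bar u$ includes $u[\theta^{\rm out}]$ and the contribution of the remainder. The field $\bar u$ is holomorphic and bounded by $Q$ on a complex $1/Q$-neighborhood of $\Omega_t^\circ$. It differs from $u[\theta^{(j)}]$ by at most $Qb$ in $C^2(\Omega_t^\circ)$. By (iii), its flow $\Phi$ satisfies (ii) with a point $\ba'=\ba+l_0e$, where $|l_0|\le Qb$. The constants in (ii) do not depend on $\rho$.

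\step{2. Coordinates on the filament.} For $|\sinh\varsigma|\le5r\lambda_*(t)$, let
\[
\Gamma(\varsigma)=\Phi\Big(t,\ba'+\frac{\sinh\varsigma}{\lambda_*(t)}\,e\Big),\qquad\varepsilon=\frac{\cosh\varsigma}{\lambda_*(t)} .
\]
For $l=\sinh\varsigma/\lambda_*$ we have $\lambda_l\asymp1/\varepsilon$. By the first estimate in (ii) and Duhamel's formula, a complex displacement $\delta l$ of the initial point produces a displacement at most $Q\lambda_l|\delta l|$, as long as $\lambda_l|\delta l|\le1/Q$. So $\Gamma$ extends holomorphically to distance $1/Q$, with $|\Gamma'|\le Q$. Since $|\varsigma|\le C\log\Lambda$, the second estimate in (ii) gives $|\Gamma(\varsigma)-\Gamma(\varsigma')|\ge|\varsigma-\varsigma'|/Q$. For $z=(\varsigma,y)$ with $|y|\le5$, define
\[
Y(z)=\Gamma+r^2\varepsilon y\,\frac{\Gamma'^\perp}{\Gamma'\cdot\Gamma'},\qquad J=\det\nb Y=r^2\varepsilon\,(1+O(Qr^2)).
\]
We fix $\rho=1/Q$ so small that
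\begin{equation}\label{chord}
|Y(z)-Y(z')|\ge4\rho\,\big(|\varsigma-\varsigma'|+J(z)|y-y'|\big).
\end{equation}

The curve $y=0$ is transported by $\bar u$, and on it $\dot\varsigma=\kappa_*\tanh\varsigma$, where $\kappa_*=\dot\lambda_*/\lambda_*\in[0,Q]$. With $n=r^2\varepsilon y$, incompressibility gives $\dot n=-\kappa_*n/\cosh^2\varsigma+O(Qn^2)$. Along the curve, $\frac d{dt}\log\varepsilon=-\kappa_*/\cosh^2\varsigma$. Hence $W=w\circ Y$ satisfies
\begin{equation}\label{W}
\rd_tW+\kappa_*\tanh\varsigma\,\rd_\varsigma W+(E+\mathcal V[W])\cdot\nb W=0,\qquad W(0)=b\,\phi\Big(\frac{\sinh\varsigma+l_0}r\Big)\phi(y).
\end{equation}
Here $E$ is holomorphic to distance $1/Q$ and bounded by $Qr^2$, and
\[
\mathcal V[W]=J^{-1}\nb^\perp\!\int\mathsf k(z,z')W(z')\,dz',\qquad\mathsf k(z,z')=\mathcal K\big(Y(z)-Y(z')\big)J(z').
\]

\step{3. A Gevrey estimate.} Put
\[
N_n(t)=b\,\Big(\frac{e^t}{r^2}\Big)^n\frac{n!^g}{(n+1)^4}.
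\]
Let $\mathcal X$ be the convex set of functions, continuous in time, which are supported in $\{|\sinh\varsigma|\le3r\lambda_*,\ |y|\le3\}$ and satisfy $|\rd^\alpha W|\le N_{|\alpha|}$ for all $\alpha$. We claim that for $W\in\mathcal X$, on $\{|\sinh\varsigma|\le4r\lambda_*,\ |y|\le4\}$,
\begin{equation}\label{V}
|\rd^\alpha\mathcal V[W]|\le Qr^{-3}(k+1)N_k,\qquad k=|\alpha| .
\end{equation}

Translate $z$ and $z'$ by the same complex vector of size $1/Q$. If $Q$ is large enough, this changes $Y(z)-Y(z')$ by a small fraction of the right side of \eqref{chord}. So $\mathsf k$ is holomorphic under such translations, with
\[
|\mathsf k|\le\frac{QJ(z')\,e^{-|\varsigma-\varsigma'|^2}}{|\varsigma-\varsigma'|+J(z)|y-y'|}.
\]
Since $J(z')\le2J(z)e^{|\varsigma-\varsigma'|}$, the integral of this bound in $z'$ is at most $QJ(z)$. Differentiate the integral by translating both variables, and use Cauchy's estimates. As
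\[
\sum_i\binom niQ^ii!\,N_{n-i}\le2N_n,
\]
we get $|\rd^\alpha\mathcal V|\le QN_{k+1}\le Qr^{-2}(k+1)^gN_k$. This proves \eqref{V} when $k+1\le\Lambda^{C_*}$.

For larger $k$, use the cruder bounds $|\mathsf k|\le\Lambda^C|z-z'|^{-1}$ and $|\nb_z\mathsf k|\le\Lambda^C|z-z'|^{-2}$, which also hold after translation. Split the integral smoothly at $|z-z'|=k^{-2}$. Let $\nb^\perp$ act as above on the near part, and on the kernel in the far part. This gives
\[
|\rd^\alpha\mathcal V|\le\Lambda^C(k^{-2}N_{k+1}+N_k\log k)\le kN_k ,
\]
if $C_*$ is large enough. So \eqref{V} holds for all $k$.

Given $W\in\mathcal X$, let $\tilde W$ solve the linear equation \eqref{W} with the field $\mathcal V[W]$. Along its characteristics, $y$ and $\sinh\varsigma/\lambda_*$ change by at most $Qr^2$, so $\tilde W$ has the required support. Apply $\rd^\alpha$ with $|\alpha|=n\ge1$, at a time when all derivatives of $\tilde W$ of order $i\le n$ are at most $N_i$. The commutator terms are estimated as follows.
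\begin{itemize}
\item The term with one derivative on $\tanh\varsigma$ is $-\alpha_1\kappa_*\cosh^{-2}\varsigma\;\rd^\alpha\tilde W$, which has a good sign.
\item By Cauchy's estimates, the remaining terms from $\tanh\varsigma$ and those from $E$ sum to at most $Qr^2nN_n$.
\item For $1\le k\le n$ we have $\binom nk^{1-g}(n-k+1)^g\le n-k+1$. By \eqref{V}, the terms from $\mathcal V$ sum to at most
\[
Qbr^{-5}N_n\sum_{k=1}^n\frac{(n+1)^4}{(k+1)^3(n-k+2)^3}\le Qbr^{-5}nN_n .
\]
\end{itemize}
The total is less than $\dot N_n=nN_n$, and the initial datum satisfies the bounds. The maximum principle and induction on $n$ give $\tilde W\in\mathcal X$.

The map $W\mapsto\tilde W$ is continuous in the uniform norm and has a precompact image. By Schauder's theorem it has a fixed point. This gives a smooth solution of $\rd_tw+(\bar u+\nb^\perp\mathcal K*w)\cdot\nb w=0$. Such solutions are unique by the $L^2$ estimate, so the fixed point is the true $w\circ Y$. Its support lies within $Qr^2$ of the curve $\Gamma$, and hence strictly inside $\Omega_t^\circ$. Therefore the solution is smooth on $[0,T]$.

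\step{4. Conclusion.} We have $\lambda_*\ge\Lambda/2$ on a final time interval of length at least $1/Q$. At such times, the bound on the characteristics shows that for $|\varsigma|\le1$,
\[
W=b\quad\text{if }|y|\le\tfrac12,\qquad W=0\quad\text{if }3\le|y|\le4 .
\]
The images of these two sets lie in the hole, where $\theta^{\rm out}$ is constant. They are parallel strips of length at least $1/Q$. Their widths, and the distance between them, are within a factor $Q$ of $\varepsilon_*=r^2/\Lambda$. Keeping in the Gagliardo integral only the pairs at distance at most $Q\varepsilon_*$, we find
\[
\nrm{\theta(t)}^p_{W^{s,p}(\mathcal U)}\ge Q^{-1}b^p\,\varepsilon_*^{\,1-sp}.
\]
Consequently
\[
\int_0^T\nrm{\theta(t)}_{W^{s,p}(\mathcal U)}\,dt\ge\Lambda^{s-\frac1p-20\sigma-o(1)},
\]
which exceeds $A$ for large $j$. This proves the theorem with $\delta^*=T$.
\end{proof}

\end{document}
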